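\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ti}{\tau_{\mathrm{in}}}
\newcommand{\te}{\tau_{\mathrm{e}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[Dynamics below the ground state]{Dynamics below the ground state and self-similarity of the minimal non-scattering solution for focusing mass-subcritical NLS}
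\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the forward dynamics below the ground state, in weighted $L^2$ space, for the focusing nonlinear Schr\"odinger equation on the line with a power slightly less than five. Every solution scatters, keeps a concentrated core forever, or converges to one universal self-similar solution. In particular, Masaki's minimal non-scattering solution is asymptotically self-similar.
\end{abstract}
\maketitle

\section{Introduction}
This article concerns the large time behavior of solutions to
\begin{equation}\tag{NLS}\label{NLS}
 i\partial_tu+\partial_x^2u=-F(u),\qquad u(0)=u_0\in\F H^1,\qquad F(u)=|u|^{p-1}u,
\end{equation}
where $x\in\R$, $3<p<5$, and $\F H^s=\{f\mid\langle x\rangle^sf\in L^2\}$. The problem is globally well-posed, with $e^{-it\Delta}u(t)\in C(\R,\F H^1)$, see \cite{NO}. Writing $\norm{\cdot}$ for the $L^2$ norm, we put
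\[
 \alpha=p-1,\qquad \sigma=\frac2\alpha-\frac12>0,\qquad \ell(f)=\norm f^{1-\sigma}\norm{xf}^{\sigma}.
\]
The quantity $\ell(u_0)$ is scale invariant. Let $Q_p$ be the ground state, that is, the positive even $H^1$ solution of $-Q_p''+Q_p=Q_p^p$.

For mass-critical and higher powers, solutions below the ground state have been classified in many settings: they scatter or blow up \cite{Do,HR,KM}. Masaki \cite{Ma1} found that the mass-subcritical problem is different. For $p$ above the Strauss exponent, which is $(3+\sqrt{17})/2$ on the line, he proved that $\ell$ attains its minimum over the data that do not scatter forward in time, and that this minimum is strictly less than $\ell(Q_p)$. The \emph{minimal non-scattering solution} is not a standing wave. Related minimizers are constructed in \cite{Ma2,Ma3}, and Killip, Masaki, Murphy and Visan \cite{KMMV} showed that the critical weighted norm of a non-scattering solution is unbounded. These works leave two questions open. How does the minimal solution behave? What else can happen below the ground state?

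We answer both questions for $p$ close to $5$. The closest earlier results concern blowup for slightly mass-\emph{supercritical} powers. Merle, Rapha\"el and Szeftel \cite{MRS} found an open set of solutions blowing up at the self-similar rate. Bahri, Martel and Rapha\"el \cite{BMR} constructed exact profiles, and Li \cite{Li} proved that they are asymptotically stable under small perturbations. Our self-similar solution describes decay at infinite time and lies between two open regimes. We do not assume that the data are close to it.

\subsection*{Main results}
\begin{definition}
A solution scatters in $\F H^s$ if $e^{-it\Delta}u(t)$ converges in $\F H^s$ as $t\to\I$. The set of $u_0$ whose solutions scatter in $\F H^1$ is denoted by $S_+$. The trapped set is
\[
 T_+=\{u_0\in\F H^1\mid \liminf_{t\to\I}\norm{u(t)}_{L^{p+1}}>0\}.
\]
\end{definition}
Let $X=\dot H^{1/4}\cap\dot H^1\subset L^4\cap L^\I$ and $\Lambda=\frac12+x\partial_x$. The function $t^{-1/\alpha+i\Omega}e^{ix^2/4t}W(x/\sqrt t)$ solves the equation for $t>0$ if and only if
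\begin{equation}\label{profile}
 W''-\Omega W+\tfrac i2(\Lambda-\sigma)W+F(W)=0.
\end{equation}

\begin{theorem}\label{main1}
There is $p_0<5$ such that, for each $p\in(p_0,5)$, equation \eqref{profile} has an even solution $W\in X\setminus\{0\}$, with some $\Omega>0$, for which the following holds. If $u_0\in\F H^1$ and $\ell(u_0)\le\ell(Q_p)$, then exactly one of these cases occurs:
\begin{enumerate}
\item $u_0\in S_+$;
\item $u_0\in T_+$;
\item there are $x_*\in\R$ and a real function $\theta$ such that
\[
 u(t,x)=t^{-\frac1{p-1}}e^{i\frac{x^2}{4t}+i\theta(t)}\,\mathcal W\Big(t,\frac{x-x_*t}{\sqrt t}\Big),
\]
where $\norm{\mathcal W(t)-W}_X\to0$ and $t\theta'(t)\to\Omega$ as $t\to\I$.
\end{enumerate}
The pair $(W,\Omega)$ depends only on $p$. As $p\uparrow5$, we have $\Omega\to\I$ and
\begin{equation}\label{law}
 \sigma=(1+o(1))\tfrac{16}{\pi}\,\Omega e^{-2\pi\Omega}.
\end{equation}
\end{theorem}

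\begin{theorem}\label{main2}
Let $p\in(p_0,5)$. Every minimizer of $\ell$ on $\F H^1\setminus S_+$ is in case (3). Every solution in case (3) satisfies
$t^{1/(p-1)}\norm{u(t)}_{L^\I}\to\norm W_{L^\I}$, and it scatters in $\F H^s$, $0\le s\le1$, if and only if $s<\sigma$.
\end{theorem}

\begin{remark}
The sets $S_+$ and $T_+$ are open and disjoint (Section 2). Hence every path from $0$ to $Q_p$ in $\{\ell\le\ell(Q_p)\}$ meets case (3), always with the same profile.
\end{remark}
\begin{remark}
Since $|u(t)|$ is bounded in $H^1$ for $t\ge1$, a trapped solution keeps a fixed amount of mass in a moving unit interval. We do not prove that this core converges to a standing wave. We also do not treat higher dimensions or powers far from $5$.
\end{remark}

The mechanism is as follows. When a soliton-like core expands, its scale-invariant mass grows at a rate proportional to $\sigma$, until radiation balances the gain. Such a balance underlies \cite{MRS}, and \eqref{law} is the counterpart of the law proved in \cite{BMR}. The reduced equations for the core go back to formal work such as \cite{LPSS}. We use the spectral property of Merle and Rapha\"el \cite{MR}, an inequality of Ogawa and Tsutsumi \cite{OT}, and a cone argument of the kind used for inertial manifolds \cite{Te}. Three ingredients are particular to this paper: virial weights chosen by minimization, a lower bound on the expansion of the core with the sharp constant, and a Lyapunov functional that reduces the threshold dynamics to one dimension.

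In Section 2 we give criteria for scattering and trapping. Section 3 contains the modulation theory and a linear estimate. In Section 4 we show that a solution which neither scatters nor is trapped enters a certain regime, and in Section 5 that it never leaves. The theorems are proved in Section 6.

\section{Criteria for scattering and trapping}
From now on $\sigma$ is small. Constants are independent of $p$ and of the solution, and $o(1)$ refers to $\sigma\to0$. We write $(f,g)=\Re\int f\bar g$ and use the unitary Fourier transform. Energy identities for $H^1$ solutions are justified by the usual regularization \cite{Caz}.

We use the time variables $t>0$, $r=-1/t$ and $\tau=\log t$. A dot means $d/d\tau$. The pseudo-conformal transform
$u(t,x)=t^{-1/2}e^{ix^2/4t}v(r,x/t)$ gives an $H^1$ solution of
\[
 iv_r+v_{xx}+t^{\alpha\sigma}F(v)=0,\qquad r<0.
\]
The solution $u$ scatters in $\F H^s$ exactly when $v$ converges in $H^s$ as $r\uparrow0$. Since $t^{\alpha\sigma}$ is integrable at $r=0$, the local theory in $H^1$ applies up to $r=0$. In particular $S_+$ is open. Put
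\[
 K=\norm{v_x}^2,\qquad \Pi=\frac{t^{\alpha\sigma}\norm v_{L^{p+1}}^{p+1}}{p+1}=\frac{t^2\norm u_{L^{p+1}}^{p+1}}{p+1},\qquad G=\Pi-\frac K2 .
\]
We regard these as functions of $\tau$. The pseudo-conformal law and the virial identity read
\begin{gather}
 \dot G=\alpha\sigma\Pi,\qquad G\ge-\tfrac18\norm{xu_0}^2,\label{pc}\\
 \partial_r^2|v|^2=\partial_x^2\mathcal S-\partial_x^4|v|^2,\qquad
 \mathcal S=4|v_x|^2-\tfrac{2\alpha}{p+1}t^{\alpha\sigma}|v|^{p+1}.\label{vir}
\end{gather}
Note that
\begin{equation}\label{intS}
 \int\mathcal S\,dx=-8G+4\alpha\sigma\Pi=4t\,\partial_r(r^2G).
\end{equation}
The scaling $v\mapsto t_1^{\sigma-1/\alpha}v(r/t_1,x/\sqrt{t_1})$ \emph{shifts} the time $\tau_1=\log t_1$ to $0$. It multiplies $\norm v_{\dot H^s}^2$ by $t_1^{\sigma-s}$, $\norm v_{L^4}^2$ by $t_1^{\sigma-1/4}$, and $G,\Pi$ by $t_1^{\sigma-1}$.

\begin{lemma}\label{small}
For each $C_0$ there is $c>0$ such that, if $\norm v_X\le C_0$ and $\norm{v_x}\le c$ at $\tau=0$, then $u_0\in S_+$.
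\end{lemma}
\begin{proof}
For $s=0,\frac14,1$ we have $\norm{F(v)}_{\dot H^s}\lesssim\norm v_{L^\I}^\alpha\norm v_{\dot H^s}$. Moreover $\norm v_{L^\I}\lesssim\norm v_{\dot H^{1/4}}^{2/3}\norm{v_x}^{1/3}$. By a continuity argument the three norms at most double on $-1\le r<0$. Duhamel's formula then gives convergence in $H^1$.
\end{proof}

We need two elementary facts. First, let $\psi\ge0$ be bounded, let $\sqrt\psi$ be $L$-Lipschitz, and let $m=\int_{\operatorname{supp}\psi}|h|^2$. Bounding $\sup\sqrt\psi|h|^2$ by the integral of its derivative gives the inequality of \cite{OT},
\begin{equation}\label{OT}
 \int\psi|h|^6\le8m^2\int\psi|h_x|^2+2L^2m^3 .
\end{equation}
Second, let $V$ and $g$ be continuous. If $V$ is touched from above at each $r$ by a $C^2$ function whose second derivative there is at most $g(r)$, then $V''\le g$ as distributions.

\begin{proposition}[trapping]\label{trap}
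The set $T_+$ is open in $\F H^1$. If $u_0\notin T_+$ and $1+\norm v_{L^2+L^4}^2\le M$ for $\tau\ge0$, then
\begin{equation}\label{Gbd}
 G\le CM^7t^{1+6\sigma}\qquad\text{for }\tau\ge0.
\end{equation}
\end{proposition}
\begin{proof}
Consider any solution with the bound $M$. Fix $0\le\chi\in C_c^\I((0,1))$ with $\int\chi=1$. For $0\le\tau\le1$ put $\rho=\chi*|v|^2$ and $m(x)=\int_{x-1}^{x+1}|v|^2$. Then
\[
 \norm\rho_{H^4}^2+\sum_{n\in\mathbb Z}\sup_{[n,n+1]}m^2\lesssim M^2 .
\]
Let $\vartheta=c_*M^{-4}$, where $c_*$ is a small constant, and define
\[
 V(r)=\min\Big\{\int\phi\rho+\frac\vartheta2\int\phi^2\ \Big|\ \phi\in L^2(\R,\R),\ \phi''\le2\Big\}.
\]
This is a projection onto a closed convex set, so $V$ is continuous and the minimum is attained. Comparing the minimizer $\phi$ with $0$ gives $\norm\phi\lesssim M/\vartheta$ and $|V|\lesssim M^2/\vartheta$. If $\phi(x_0)=-h<0$, then $\phi\le-h+(x-x_0)^2$ on one side of $x_0$. Hence $-\phi\lesssim\norm\phi^{4/5}$.

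Let $\psi=2-\phi''$, a nonnegative measure, and let $k(x)=(3-|x|)_+$. For a bounded interval $J$ and $0\le\epsilon\le\frac12$, the function $\phi-\epsilon k*(\mathbf 1_J\psi)$ is admissible. Therefore $k*(\rho+\vartheta\phi)\le0$ on $\operatorname{supp}\psi$. On this set,
\[
 m\le k*\rho\lesssim\vartheta(M/\vartheta)^{4/5}=c_*^{1/5}.
\]
Use $|v|^{p+1}\le2m^{-1}|v|^6+m|v|^2$ and \eqref{OT}. If $c_*$ is small, we get $\chi*\mathcal S\ge-Cm^2$ on $\operatorname{supp}\psi$. The mass of $\psi$ on a unit interval is $O(1+\norm\phi)$. With $\phi$ frozen, \eqref{vir} thus gives
\[
 \partial_r^2\int\phi\rho=2\int\mathcal S-\int\chi*\mathcal S\,d\psi-\int\phi\,\partial_x^4\rho\le2\int\mathcal S+CM^7 .
\]
Hence $V''\le2\int\mathcal S+CM^7$.

Put $e(\tau)=\int\chi(\tau'-\tau)\exp(-2\tau')G(\tau')\,d\tau'$. Test the last inequality with $|r|\chi(\tau)$ and use \eqref{intS}. This gives $\dot e(0)\ge-CM^7$. By scaling,
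\begin{equation}\label{mono}
 \dot e(\tau)\ge-CM^7t^{-1+6\sigma}\qquad(\tau\ge0).
\end{equation}
So $e$ has a limit, which lies in $[0,\I]$ by \eqref{pc}. Recall that $G$ is nondecreasing. If the limit is positive, then $\liminf\Pi/t^2\ge\liminf G/t^2>0$, so $u_0\in T_+$. If it is zero, then \eqref{mono} yields \eqref{Gbd}, and $u_0\notin T_+$ by \eqref{pc}.

Finally, take $M=1+\norm{u_0}^2$. For a suitable $C'$, we have shown that $u_0\in T_+$ if and only if $e(\tau)>C'M^7t^{-1+6\sigma}$ for some $\tau\ge0$. This is an open condition.
\end{proof}

\section{Modulation theory and a linear estimate}
Let $Q=Q_5=3^{1/4}(\cosh2y)^{-1/2}$ and $E(f)=\frac12\norm{f_y}^2-\frac16\norm f_{L^6}^6$. We have $\norm Q^2=\sqrt3\pi/2$ and $\frac16\norm Q_{L^6}^6=\frac14\norm Q^2$. Set $c_0=\norm{yQ}^2/(4\norm Q^2)$. The linearized operator is
\[
 Lh=-h_{yy}+h-\mathcal Vh,\qquad \mathcal Vh=5Q^4\Re h+iQ^4\Im h .
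\]
It satisfies
\begin{equation}\label{alg}
\begin{gathered}
 L(iQ)=LQ'=0,\qquad L\Lambda Q=-2Q,\\
 L(iyQ)=-2iQ',\qquad L(iy^2Q)=-4i\Lambda Q .
\end{gathered}
\end{equation}
We impose the orthogonality conditions
\begin{equation}\label{orth}
 (h,Z_j)=0,\qquad (Z_1,\dots,Z_6)=(i\Lambda^2Q,\ \Lambda Q,\ yQ,\ iQ',\ i\Lambda Q,\ Q).
\end{equation}
We use three known facts. The first two are the standard consequences of the variational characterization of $Q$ \cite{We,MR}. The third is the spectral property, proved on the line in \cite{MR}; see also \cite{YRZ} for its statement.
\begin{itemize}
\item[(Q1)] If $h\in H^1$ satisfies \eqref{orth}, then $(Lh,h)\gtrsim\norm h_{H^1}^2$.
\item[(Q2)] Let $\eta$ be small, $\norm f^2\le\norm Q^2+\eta$, $E(f)\le\eta$ and $\frac12\le\norm{f_y}\le2$. Then $\norm f^2\ge\norm Q^2-C\eta$. After a phase rotation, a translation and a unitary dilation by a factor $\simeq1$, we have $\norm{f-Q}_{H^1}\lesssim\sqrt\eta$.
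\item[(Q3)] If $h\in H^1$ satisfies \eqref{orth}, then $2\norm{h_y}^2+(y\mathcal V'h,h)\gtrsim\norm{h_y}^2$.
\end{itemize}
Here $\mathcal V'$ is the $y$-derivative of $\mathcal V$. Let $\norm\cdot_\loc$ and $\norm\cdot_*$ be the $H^1$ norms for the measures $e^{-|y|/2}dy$ and $e^{|y|/2}dy$. Since $\int Q$ and $\int\Lambda Q$ are nonzero, \eqref{orth} and Hardy's inequality imply
\begin{equation}\label{hardy}
 \norm h_\loc+\norm{h/\langle y\rangle}\lesssim\norm{h_y}.
\end{equation}

A \emph{frame} $(\mu,\theta,\bar x)$ represents $v$ as
\[
 t^\sigma v(r,x)=\mu^{-2/\alpha}e^{i\theta}f(s,y),\qquad y=\frac{x-\bar x}\mu,\qquad ds=\frac{dr}{\mu^2}.
\]
Put $\kappa=t\mu^2$, $\lambda=-\mu_s/\mu$, $\omega=\theta_s$ and $\nu=\bar x_s/\mu$. Then
\begin{gather}
 \tau_s=\kappa,\qquad\kappa_s=\kappa(\kappa-2\lambda),\qquad\norm f^2=(t\kappa)^\sigma\norm v^2,\label{frame}\\
 f_s=i(f_{yy}-\omega f+F(f))-\lambda\Lambda f+\nu f_y+\sigma(\kappa-\lambda)f.\label{feq}
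\end{gather}
The quantities $f,\kappa,\lambda,\omega,\nu$ and $\bar x/\mu$ are invariant under shifts. We say that $v$ is \emph{near $Q$} if $\norm{f-Q}_X$ is small in some frame. From now on we only consider $u_0\notin S_+$. Lemma \ref{small} then shows that $\kappa\lesssim1$ in such a frame.

The operator $L$ is invertible on real even functions. We can therefore choose real even $\rho_j$, which are $O(\langle y\rangle^Ce^{-|y|})$ with their derivatives, so that $P=Q+\sum_{j=1}^{11}\beta^j\rho_j$ solves $P''-P+\frac\beta4y^2P+P^5=O(\beta^{12})$. As $L\rho_1=y^2Q/4$, \eqref{alg} gives
\begin{equation}\label{massP}
 \norm P^2=\norm Q^2(1+c_0\beta)+O(\beta^2).
\end{equation}
The error $\Psi=P''-P+\frac\beta4y^2P+F(P)$ is $O((\sigma+\beta^{12})e^{-3|y|/4})$. The same bound holds for $\beta\partial_\beta\Psi$, and for two $y$-derivatives of both. Put
\[
 R=e^{i\varphi}P,\qquad\varphi=\xi y-by^2/4,\qquad (E_1,\dots,E_6)=-(iR,\Lambda R,-R_y,\partial_\xi R,\partial_bR,\partial_\beta R).
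\]
Let $e_j$ be the value of $E_j$ at $\xi=b=\beta=0$. The matrix $(e_j,Z_k)$ is triangular with nonzero diagonal, and $(e_j,Z_k)=0$ for $j\le2<k$. By the implicit function theorem, a solution near $Q$ has a unique decomposition
\[
 f=R+\eps,\qquad\eps\text{ satisfies }\eqref{orth},\qquad |\xi|+|b|+|\beta|+\norm\eps_X\simeq\norm{f-Q}_X,
\]
with parameters $(\mu,\theta\bmod2\pi,\bar x,\xi,b,\beta)$ of class $C^1$ in time. We always use this frame. Define
\[
 m=(\omega-1-\xi^2,\ \lambda-b,\ \nu-2\xi,\ \xi_s+b\xi,\ b_s+b^2-\beta,\ \beta_s).
\]
Substitution into \eqref{feq} gives
\begin{equation}\label{epseq}
\begin{aligned}
 \eps_s&=i(\eps_{yy}-\omega\eps+F(R+\eps)-F(R))-\lambda\Lambda\eps+\nu\eps_y+\sigma(\kappa-\lambda)\eps+\mathcal R,\\
 \mathcal R&=\textstyle\sum_jm_jE_j+\sigma(\kappa-\lambda)R+ie^{i\varphi}\Psi .
\end{aligned}
\end{equation}
Pair this with $Z_k$. By \eqref{alg}, $(iL\eps,Z_k)=0$ for $k\ge3$. Hence
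\begin{equation}\label{mod}
 |m|\lesssim\norm\eps_\loc+\sigma+\beta^{12},\qquad
 \sum_{j\ge3}|m_j|\lesssim\norm{f-Q}_X\norm\eps_\loc+\sigma+\beta^{12}.
\end{equation}

Radiation moves to low frequencies in this frame, so we measure it with a norm that discounts them. For $0<a\le1$ let $w_a(k)=1-e^{-|k/a|^{1/2}}$, and let $\Gamma_a$ be the Fourier multiplier $1-w_a$. Put
\[
 \norm h_a^2=\norm{h_y}^2+\int w_a|\hat h|^2,\qquad \D(h)=\norm{h_y}^2+\int kw_a'|\hat h|^2 .
\]
Then $\norm h_X\lesssim\norm h_a\le\norm h_{H^1}$, and $\norm h_a\lesssim a^{-1/4}\norm h_X$. Splitting at $|k|=a$ and using the Cauchy--Schwarz inequality, we find
\begin{equation}\label{norms}
 a^2\norm h_a^2\lesssim\D\lesssim\norm h_a^2,\qquad\norm{\Gamma_ah}_{L^\I}^2\lesssim a\D,\qquad\norm h_{L^\I}^4\lesssim\norm h_a^2\,\D .
\end{equation}
Since $e^{-|k|^{1/2}}$ is the characteristic function of a probability law, $\int w_a|\hat h|^2$ is an average of $\frac12\norm{h(\cdot+z)-h}^2$ over $z$. Thus, uniformly in $a$,
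\begin{equation}\label{comp}
\begin{aligned}
 \norm{F(h)}_a&\lesssim\norm h_{L^\I}^\alpha\norm h_a,\\
 \norm{F(h)-F(\tilde h)}_a&\lesssim(\norm h_a+\norm{\tilde h}_a)^\alpha\norm{h-\tilde h}_a .
\end{aligned}
\end{equation}
In what follows, $a=b^2$.

\begin{proposition}[linear estimate]\label{lin}
Let $C_0>0$. For small $b>0$ there is a quadratic form $\E$, depending on $b$, with $\E(h)\simeq\norm h_a^2$ under \eqref{orth} and with the following property. Suppose that $h\in C(J,H^1)$ satisfies \eqref{orth} and
\begin{equation}\label{heq}
 h_s=-iLh-i(\omega-1)h-\lambda\Lambda h+\nu h_y+\textstyle\sum_jn_je_j+g_1+g_2
\end{equation}
with real $n_j$, where
\[
 |\omega-1|+|\nu|\le b,\quad|\lambda-b|+|b_s|/b\le b/10,\quad\norm{g_1}_*\le C_0b\norm h_\loc+\gamma .
\]
Then
\begin{equation}\label{lyap}
 \E_s\le-\tfrac b4\D+C\gamma\D^{1/2}+C\norm{g_2}_a\norm h_a .
\end{equation}
\end{proposition}
\begin{proof}
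Let $0\le\chi\le1$ be smooth, equal to $1$ on $(-\I,1]$ and to $0$ on $[2,\I)$. For large constants $A$ and $N$, put $\phi(y)=y\chi(\log|y|/\log N)$ and
\[
 \E=\E_0-AbI,\qquad \E_0=(Lh,h)-(\Gamma_ah,h)=\norm h_a^2-(\mathcal Vh,h),\qquad I=\Im\int\phi\bar hh_y .
\]
Let $\tilde h=(1-\Gamma_a)^{1/2}h$. Then $\norm h_a\lesssim\norm{\tilde h}_{H^1}\le\norm h_a$ and $\norm{h-\tilde h}_{L^\I}\lesssim b\norm h_a$. So $\tilde h$ satisfies \eqref{orth} up to $O(b\norm h_a)$, and (Q1) gives $\E_0\simeq\norm h_a^2$. The same holds for $\E$ once $b$ is small in terms of $A$ and $N$.

Below, ``$\cdots$'' denotes terms bounded by the last two terms of \eqref{lyap}. Pairing \eqref{heq} with $Z_k$ shows that, up to $O(\gamma+\norm{g_2}_a)$, we have $n_1,n_2=O(\norm h_\loc)$ and $n_j=O(b\norm h_\loc)$ for $j\ge3$. Also $(Lh,e_1)=(Lh,e_2)=0$. Using \eqref{hardy} and \eqref{norms}, we compute
\begin{align}
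 \partial_s(Lh,h)&=-2\lambda\norm{h_y}^2+O(b\norm h_\loc^2)+\cdots,\notag\\
 \partial_s(\Gamma_ah,h)&=\Big(\lambda+\frac{a_s}a\Big)\int kw_a'|\hat h|^2+2\Big(\Gamma_ah,\,i\mathcal Vh+\sum n_je_j+g_1+g_2\Big).\label{low}
\end{align}
The last pairing is $O(b\D^{1/2}\norm h_\loc)+\cdots$. Hence, with $C_1$ depending only on $C_0$,
\[
 \partial_s\E_0\le-\tfrac b2\D+C_1b\norm h_\loc^2+\cdots .
\]

The term $-iLh$ contributes to $I_s$ the amount
\[
 2\int\phi'|h_y|^2-\frac12\int\phi'''|h|^2+(\phi\mathcal V'h,h).
\]
We have $\phi'\ge\mathbf 1_{[-N,N]}-C/\log N$ and $|\phi'''|\le C\langle y\rangle^{-2}/\log N$. Extend $h|_{[-N,N]}$ continuously by constants. The extension satisfies \eqref{orth} up to $O(e^{-N/2}\norm{h_y})$, and (Q3) applies to it by approximation. Together with \eqref{hardy}, this bounds the above contribution from below by $c\norm h_\loc^2-C\norm{h_y}^2/\log N$.

If $\phi$ were $y$, the terms $n_1e_1$ and $n_2e_2$ would contribute multiples of $(h,Z_2)$ and $(h,Z_1)$, which vanish. So they contribute $O(e^{-N/2}\norm{h_y}^2)+\cdots$. Altogether,
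\[
 I_s\ge(c-C_Nb)\norm h_\loc^2-C\norm{h_y}^2/\log N+\cdots .
\]
Take $A=2C_1/c$, then $N$ large, and then $b$ small.
\end{proof}

\section{A virial inequality and its application}
In Sections 4 and 5 we assume $u_0\notin S_+\cup T_+$. Put $\tau_*=100\log(1/\sigma)$ and $\tau^*=\sigma^{-1/10}$.

\begin{lemma}\label{window}
Let $\eta\ge\sigma^{9/10}$ be small. Suppose that $G(0)\ge-1/\sigma$ and that, for all $\tau\ge0$,
\[
 v=\tilde v+z,\qquad\norm{\tilde v}^2\le\norm Q^2+\eta,\qquad\norm z_X\le1 .
\]
Then $v$ is near $Q$ on $[\tau_*,\tau^*]$, with $\norm{f-Q}_X+\kappa\lesssim\sqrt\eta$. If $z=0$, one may replace $X$ by $H^1$. For $\tau_0,\tau_1\in[\tau_*,\tau^*]$ with $0\le\tau_1-\tau_0\le1$,
\begin{equation}\label{three}
 \norm{yQ}^2(\kappa(\tau_1)-\kappa(\tau_0))\ge8\int_{\tau_0}^{\tau_1}\frac Gt\,d\tau-C\eta-C\sqrt{\eta(\kappa(\tau_0)+\kappa(\tau_1))}.
\end{equation}
\end{lemma}
\begin{proof}
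We work on $[\tau_*,2\tau^*]$, where $t^\sigma=1+O(\eta)$. Proposition \ref{trap} gives $G\lesssim t$. Lemma \ref{small}, after a shift, gives $K\gtrsim t$. In a frame with $\norm{f_y}=1$ we thus have $\kappa\lesssim1$ and $\mu\lesssim\sigma^{50}$. In this frame $z$ is $O(\sigma)$ in $X$. The function $\tilde f$ representing $\tilde v$ has $\norm{\tilde f}^2\le\norm Q^2+C\eta$, and $E(\tilde f)\le C\sigma$ because $G\ge-1/\sigma$. Now (Q2) gives the bounds on $f-Q$, and also
\begin{equation}\label{masses}
 \norm{\tilde v}^2=\norm Q^2+O(\eta),\qquad(t\kappa)^\sigma=1+O(\eta).
\end{equation}
By \eqref{mod}, $|\partial_r\mu^2|=2|\lambda|\lesssim\sqrt\eta$. Let $r_0,r_1,r_2$ correspond to $\tau_0,\tau_1,2\tau^*$, and put $A=|r_0|^{1/2}$. Integrating from $r_2$ gives $\mu^2\lesssim\sqrt\eta A^2$ on $[r_0,r_2]$. In particular $\kappa(\tau_0)\lesssim\sqrt\eta$.

Choose $\phi$ smooth, even and nondecreasing on $[0,\I)$, with $\phi''\le2$, $\phi=x^2$ for $|x|\le1$, and $\phi$ equal to a constant $\phi_\I$ for $|x|\ge3$. On $[r_0,r_2]$ define
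\[
 V(r)=A^2\phi_\I\norm Q^2+\min_{x_0}A^2\int\Big(\phi\Big(\frac{x-x_0}A\Big)-\phi_\I\Big)|v|^2dx .
\]
By \eqref{masses}, the expression being minimized, with the constant included, is $A^2\int\phi((x-x_0)/A)|\tilde v|^2+O(\eta A^2)$. Since $\norm{\tilde f-Q}\lesssim\sqrt\eta$, every minimizer has $|x_0-\bar x|\le A/2$, and
\begin{equation}\label{Vsize}
 V=\norm{yQ}^2\mu^2+O(\sqrt\eta A\mu+\eta A^2).
\end{equation}
Put $\psi=2-\phi''((x-x_0)/A)$. The mass of $\tilde v$ on $\operatorname{supp}\psi$ is $O(\eta)$. By $|v|^{p+1}\lesssim|\tilde v|^6+|\tilde v|^2+|z|^{p+1}$ and \eqref{OT}, we get $\int\psi\mathcal S\ge-C\eta A^{-2}$. The fourth-order term in \eqref{vir} contributes $O(\eta A^{-2})$. Hence $V''\le2\int\mathcal S+C\eta A^{-2}$.

Let $H=V-8|r|\int_{r_0}^rG\,dr'$. By \eqref{pc} and \eqref{intS}, $H''\le C\eta A^{-2}$. Moreover $H(r_2)\ge-C\eta A^2$, by \eqref{Vsize} and $G\lesssim t$. Since $r_2/r_0\le e^{-\tau^*}$, concavity gives
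$H(r_1)/|r_1|\ge H(r_0)/|r_0|-C\eta$. With \eqref{Vsize}, this is \eqref{three}.
\end{proof}

Now assume also $\ell(u_0)\le\ell(Q_p)$. We scale so that $\norm{xu_0}/\norm{u_0}=\norm{xQ_p}/\norm{Q_p}$. Then $\norm{u_0}^2\le\norm Q^2+C\sigma$ and $G\ge-C$.

\begin{proposition}[entrance]\label{entry}
There is a time $\ti\in[\tau^*/4,\tau^*/2]$ at which $b>0$ and
\[
 b^2\simeq\sigma^{9/10},\quad\beta=(1+o(1))b^2,\quad\kappa=(2+o(1))b,\quad|\xi|+\norm\eps_{H^1}=o(b).
\]
\end{proposition}
\begin{proof}
Apply Lemma \ref{window} with $z=0$ and $\eta=\sigma^{9/10}$. We have $\Pi=(1+o(1))\norm Q^2t/(4\kappa)$. Insert this into \eqref{pc} and sum \eqref{three} over unit intervals. The errors add up to $O(\eta^{3/4}\tau^*)=o(\sqrt\sigma)$. Hence, for all $\tau_*\le\tau_0\le\tau_1\le\tau^*$,
\[
 \kappa(\tau_1)+\sqrt\sigma\ge\kappa(\tau_0)+\int_{\tau_0}^{\tau_1}j\,d\tau,\qquad
 j(\tau)=(1-o(1))\frac{2\sigma}{c_0}\int_{\tau_*}^\tau\frac{e^{\tau'-\tau}}{\kappa(\tau')}d\tau' .
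\]
Fix $\tau_1$. The function $Y(\tau)=\kappa(\tau_1)+\sqrt\sigma-\int_\tau^{\tau_1}j$ is nondecreasing and dominates $\kappa$. So $Y\dot Y\ge(1-o(1))2\sigma c_0^{-1}(1-e^{\tau_*-\tau})$. Integration shows that
\begin{equation}\label{sharp}
 c_0\kappa^2/4\ge(1-o(1))\sigma\tau\qquad\text{on }J=[\tau^*/4,\tau^*/2].
\end{equation}
In particular $\kappa\simeq\sqrt\eta$ on $J$. By \eqref{feq}, \eqref{alg} and \eqref{orth},
\[
 \partial_s(f,y^2Q)=(\lambda-b)\norm{yQ}^2+O(\eta).
\]
Combined with \eqref{frame}, this gives $\int_J(\kappa-2b)\,ds=O(1+\sqrt\eta|J|)$, whereas $\int_J\kappa\,ds=|J|$. So there is $\ti\in J$ with $2b\ge(1-o(1))\kappa$.

We compare this with the available mass. By \eqref{massP} and $(\eps,Q)=0$,
\[
 \norm f^2=\norm Q^2(1+c_0\beta)+O(\beta^2+\sqrt\eta\norm\eps).
\]
Hence $\beta=O(\eta)$. Expand $2E+\norm\cdot^2$ at $Q$ and use \eqref{alg} and $E(f)\le C\sigma$. We obtain
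\[
 \norm Q^2(1+c_0b^2+\xi^2)+(L\eps,\eps)-o(\eta)\le\norm f^2=(t\kappa)^\sigma\norm{u_0}^2\le\norm Q^2(1+\sigma\tau)+o(\eta).
\]
At $\ti$, \eqref{sharp} gives $c_0b^2\ge\sigma\tau-o(\eta)$. By (Q1), $\xi^2+\norm\eps_{H^1}^2=o(\eta)$, and all these inequalities are equalities up to $o(\eta)$. The assertions follow.
\end{proof}

\section{Long-time control of the core}
Fix a small constant $\zeta>0$, take $\sigma$ small in terms of $\zeta$, and put $\delta=1/\log(1/\sigma)$. Consider the conditions
\begin{equation}\label{reg}
 \sigma^{19/20}\le\beta\le\delta,\qquad0<b\le2\kappa,\qquad|b^2-\beta|+b|\xi|+b\norm\eps_a\le\zeta b^2 .
\end{equation}
They hold strictly at $\ti$. Let $\te\le\I$ be the supremum of the times up to which they hold. We shall prove that $\te=\I$. Put
\[
 q=(q_1,q_2,q_3,q_4)=\Big(\log\frac\kappa{2b},\ \frac{\bar x}\mu,\ \frac\xi b,\ \log\frac{b^2}\beta\Big).
\]

\begin{lemma}\label{stable}
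The following hold between $\ti$ and $\te$.
\begin{enumerate}
\item We have $\beta\gtrsim\sigma^{9/10}$, and the last condition of \eqref{reg} holds with $C\zeta^2$ in place of $\zeta$. If $\te=\I$, then $\sigma\lesssim b^{46}$ for large $\tau$.
\item On $\tau$-intervals of length at most $\delta^{-4}$, $\beta$ changes by a factor $1+O(\zeta^2)$.
\item If $\sigma\lesssim b^{46}$ and $b\ge b_0$ after a time $\tau_1$, then after $\tau_1+b_0^{-6}$,
\begin{equation}\label{fine}
 \sigma+\norm\eps_a+|m|\le b^{20}.
\end{equation}
\item After a translation of $v$, $|q|\lesssim\zeta$ for $\tau\le\te-\delta^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{mod},
\begin{equation}\label{rates}
 |\omega-1|+|\nu|+|\lambda-b|+|b_s|/b\lesssim\zeta b .
\end{equation}
Equation \eqref{epseq} has the form \eqref{heq} with $n=m$, $\gamma=C(\sigma+b^{24})$ and $g_2=iF(\eps)+\sigma(\kappa-\lambda)\eps$. By \eqref{norms} and \eqref{comp},
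\[
 \norm{F(\eps)}_a\norm\eps_a\lesssim\norm\eps_a^{2+\alpha/2}\D^{\alpha/4}\lesssim b^{2\alpha-4}\D\le b^3\D .
\]
As $\sigma=o(b^2)$, Proposition \ref{lin} yields, for $\E=\E(\eps)$,
\begin{equation}\label{Es}
 \E_s\le-\tfrac b8\D+o(\sigma b)+Cb^{47},\qquad\D\gtrsim b^4\E .
\end{equation}
We replace $\beta$ by a quantity with a better derivative:
\[
 B=\frac1{c_0}\log\frac{\norm f^2-(\Gamma_a\eps,\eps)}{\kappa^{2\sigma}\norm Q^2}=\beta+O(b\norm\eps_a)+o(b^2).
\]
Use $\partial_s\norm f^2=2\sigma(\kappa-\lambda)\norm f^2$, \eqref{frame} and \eqref{low}. Since $(\eps,iF(\eps))=0$, we have $|(\Gamma_a\eps,iF(\eps))|\le\norm\eps_a\norm{F(\eps)}_a$. We obtain
\begin{equation}\label{Bs}
 B_s=2\sigma\lambda/c_0+O(b\D+b^{47})+o(\sigma b).
\end{equation}

(1) At a time where $\E=\zeta^4B$, these estimates give
\[
 (\E-\zeta^4B)_s\le-c\zeta^4b^7-c\zeta^4\sigma b+o(\sigma b)+Cb^{47}<0.
\]
Hence $\E\le\zeta^4B$ throughout. It follows that $\norm\eps_a\lesssim\zeta^2b$ and $|B-\beta|+|B_s|/b+|m_4|+|m_5|\lesssim\zeta^2b^2$. Therefore
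\[
 \Big(\frac{b^2}B-1\Big)_s=-2b\Big(\frac{b^2}B-1\Big)+O(\zeta^2b),\qquad\Big(\frac\xi{\sqrt B}\Big)_s=-b\frac\xi{\sqrt B}+O(\zeta^2b).
\]
Both quantities stay $O(\zeta^2)$. Next, for a large constant $C_2$, we have $B-C_2\E\simeq b^2$ and $(B-C_2\E)_s\ge c\sigma b-Cb^{47}$. So $B-C_2\E$ increases at a rate $\gtrsim\sigma b$ as long as it is below $c\sigma^{1/23}$. This gives the other two claims.

(2) Integrate \eqref{Bs}, bound $\int b\D\,ds$ by \eqref{Es}, and use $b\,ds\le2\,d\tau$. The variation of $B$ is $O(\zeta^4B+\delta^{-4}(\sigma+b^{46}))=O(\zeta^4B)$.

(3) By \eqref{Es} and \eqref{Bs}, $(\E/B^{21})_s\le b^5(C-c\,\E/B^{21})$. Since $ds\gtrsim d\tau$, we get $\E\lesssim b^{42}$ after the stated time. Then use \eqref{mod}.

(4) The bounds on $q_3,q_4$ are part of \eqref{reg}. By \eqref{rates}, $|\bar x_s|\lesssim-\zeta\mu_s$. So $\bar x$ has a limit $x_*$ at $\te$, and $|\bar x-x_*|\lesssim\zeta\mu$. We translate $x_*$ to $0$. Finally, $\dot q_1=1-(1+O(\zeta))e^{-q_1}$. If $|q_1|>C\zeta$ at some time, then $q_1$ leaves its allowed range $[-\log4,C/\delta]$ within time $\delta^{-2}$.
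\end{proof}

The next lemma separates the core from the radiation that it has already emitted.

\begin{lemma}\label{mass}
Shift a time $\tau_1\in[\ti,\te)$ to $0$, and mark the values at this time by the subscript $1$. There is a solution $z$ of $iz_r+z_{xx}=0$ with $\norm z_X\le1$ and $\norm z_{L^\I}\lesssim\mu_1^{-2/\alpha}b_1^{5/4}\norm{\eps_1}_a$ such that, from this time up to $\te$,
\[
 \norm{v-z}^2\le\norm Q^2(1+c_0\beta_1)+Cb_1^{1/4}\norm{\eps_1}_a+o(\beta_1).
\]
\end{lemma}
\begin{proof}
Let $z$ be represented by $\Gamma_{b_1^3}\eps_1$ at the initial time. The Fourier transform of this function has $L^1$ norm $O(b_1^{5/4}\norm{\eps_1}_a)$. This and $b_1\lesssim\mu_1^2\lesssim1$ give the bounds on $z$. Since $w_{b^3}\lesssim b^{-1/2}w_{b^2}$, the asserted inequality holds initially. Later,
\begin{equation}\label{dmass}
 \big|\partial_r\norm{v-z}^2\big|\le2t^{\alpha\sigma}\int|v|^p|z|\,dx .
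\end{equation}
Up to $\te$ we have $t^{\alpha\sigma}\norm v_{L^p}^p\,dr\lesssim\mu^{1/2-\sigma}ds$. By \eqref{rates}, $(\mu^{1/2-\sigma}/b)_s\le-c\mu^{1/2-\sigma}$. So the integral of \eqref{dmass} is $O(b_1^{1/4}\norm{\eps_1}_a)$.
\end{proof}

To compare two solutions, we write $t^\sigma v=t^{1/\alpha}e^{i\theta}\mathcal W(\tau,\sqrt t\,x)$. Then $\dot\theta=\omega/\kappa$ and
\begin{equation}\label{Weq}
 i\dot{\mathcal W}+\mathcal W''-\dot\theta\,\mathcal W+\tfrac i2(\Lambda-\sigma)\mathcal W+F(\mathcal W)=0 .
\end{equation}

\begin{proposition}[one-dimensional reduction]\label{diff}
Let $v$ and $v^\sharp$ satisfy \eqref{reg}, \eqref{fine} and $|q|\lesssim\zeta$ on an interval $(\tau_1,\tau_2)$, where $\tau_2\le\I$. Suppose that $D=\log(\beta/\beta^\sharp)$ satisfies $|D|\le\zeta$. Then there is a function $d$ such that
\begin{gather}
 |q-q^\sharp|+b\norm{\mathcal W-\mathcal W^\sharp}_X+b|\dot\theta-\dot\theta^\sharp|\lesssim d,\qquad|\dot D|\lesssim b^6d,\label{d1}\\
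 d\lesssim|D|+\exp\Big(-c\int_{\tau_1}^\tau b^4\Big)+\exp\Big(-c\int_\tau^{\tau_2}b^4\Big).\label{d2}
\end{gather}
\end{proposition}
\begin{proof}
Put $d_0=|q-q^\sharp|+|D|$ and $n=m-m^\sharp$. Let $\varrho=\mu/\mu^\sharp$, $y_0=(\bar x-\bar x^\sharp)/\mu^\sharp$ and $\mathcal Tg(y)=\varrho^{2/\alpha}g(\varrho y+y_0)$. Then $|\varrho-1|+|y_0|\lesssim d_0$ and $|\varrho_s|+|\partial_sy_0|\lesssim d_0+|n|$.

The function $\mathcal Tf^\sharp$ represents $v^\sharp$ in the frame $(\mu,\theta^\sharp,\bar x)$. So $\mathcal T\eps^\sharp$ solves \eqref{epseq} with the same $s,\kappa,\lambda,\nu$, and with $\omega,R,\mathcal R$ replaced by $\varrho^2\omega^\sharp,\mathcal TR^\sharp,\varrho^2\mathcal T\mathcal R^\sharp$. Hence $h_0=\eps-\mathcal T\eps^\sharp$ solves \eqref{heq} with
\[
 g_2=i(F(\eps)-F(\mathcal T\eps^\sharp))+\sigma(\kappa-\lambda)h_0-i(\omega-\varrho^2\omega^\sharp)\mathcal T\eps^\sharp .
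\]
In $g_1$, each difference of profiles or of parameters is multiplied by $\eps^\sharp$, $m^\sharp$, $\sigma$ or $\beta^{12}$. Thus \eqref{fine} and \eqref{comp} give
\[
 \norm{g_1}_*\lesssim b\norm{h_0}_\loc+b|n|+b^{20}d_0,\qquad\norm{g_2}_a\lesssim b^{20}(\norm{h_0}_a+d_0+|n|).
\]
We have $(h_0,Z_k)=(\eps^\sharp,Z_k-\mathcal T^*Z_k)=O(b^{20}d_0)$. By \eqref{epseq}, its $s$-derivative is $O(b^{20}(d_0+|n|))$. Pairing the equation with $Z_k$ therefore gives $|n|\lesssim\norm{h_0}_\loc+b^{20}d_0$.

Choose $c_j=O(b^{20}d_0)$ so that $h=h_0-\sum c_je_j$ satisfies \eqref{orth}. The derivatives of the $c_j$ are absorbed into the coefficients of the $e_j$. Proposition \ref{lin} applies with $\gamma=Cb^{20}d_0$, and it yields
\[
 \E(h)_s\le-cb^5\E(h)+Cb^{20}d_0\,\E(h)^{1/2}.
\]
Put $H=\beta^{-5}\E(h)^{1/2}$. Then $|n|\lesssim b^{10}H+b^{20}d_0$.

By the definition of $m$, we have $\dot q=\Phi(q)+\mathcal Ym$ and $(\log\beta)^{\textstyle\cdot}=m_6/(\beta\kappa)$. Here $\mathcal Y$ and its derivatives with respect to $(q,\log\beta)$ are $O(b^{-3})$, and
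\begin{align*}
 \Phi_1&=1-e^{-q_1}-\Phi_4/2,&\Phi_2&=e^{-q_1}(q_2/2+q_3),\\
 \Phi_3&=-q_3(e^{-q_1}+\Phi_4)/2,&\Phi_4&=e^{-q_1}(e^{-q_4}-1).
\end{align*}
The eigenvalues of $\Phi'(0)$ are $\pm1$ and $\pm\frac12$. Let $U$ and $Y$ be the lengths of the unstable and stable parts of $q-q^\sharp$ in an eigenbasis, and put $d=U+Y+H+|D|$. Then $d\le1$ and \eqref{d1} holds. Almost everywhere,
\begin{equation}\label{cone}
\begin{gathered}
 \dot U\ge\tfrac12U-C\zeta(U+Y)-Cb^6d,\qquad\dot Y\le-\tfrac12Y+C\zeta(U+Y)+Cb^6d,\\
 \dot H\le-cb^4H+Cb^6d .
\end{gathered}
\end{equation}
Consequently, the logarithmic derivative of $U-Y-H-|D|$ is at least $cb^4$ wherever this function is positive. So it is bounded by the last term of \eqref{d2}. Likewise, the logarithmic derivative of $Y+H-U/2-|D|$ is at most $-cb^4$ wherever it is positive. So it is bounded by the middle term of \eqref{d2}. These two bounds give \eqref{d2}.
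\end{proof}

\begin{proposition}\label{global}
We have $\te=\I$.
\end{proposition}
\begin{proof}
Suppose not. By Lemma \ref{stable} (1), either $\beta=\delta$ or $\kappa=b/2$ at $\te$.

\emph{Case 1: $\beta(\te)=\delta$.} We show that the solution is almost self-similar at some time, and that this is incompatible with the size of $\beta$.

Let $\tau_1-\delta^{-4}$ be the last time at which $\beta=\delta/4$. By Lemma \ref{stable}, $\tau_1<\te$ and $\beta(\tau_1)\le\delta/2$. Moreover $\beta\simeq\delta$ and \eqref{fine} hold on $[\tau_1,\te]$. Suppose $\te-\tau_1\le1/\sigma$, and take $z$ from Lemma \ref{mass}. In the frame at $\te$, the function $v-z$ is $R+O_{L^\I}(b^{20})$. Its mass is therefore at least $\norm Q^2(1+c_0\delta)-o(\delta)$. By \eqref{frame} and Lemma \ref{mass}, this mass is at most $e^{\sigma(\te-\tau_1)}\norm Q^2(1+c_0\delta/2+o(\delta))$. In any case we conclude that
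$\te-\tau_1\gtrsim\delta/\sigma$.

For $0<h\le1$, apply Proposition \ref{diff} to $v$ and its shift by $h$. Write $D_h$ and $d_h$ for the resulting functions. Let $J$ be the interval of length $\sigma^{-1/2}$ at the center of $[\tau_1,\te]$. On $J$ the exponentials in \eqref{d2} are less than $\exp(-\sigma^{-3/4})$. If $D_h$ has a zero in $J$, Gronwall's inequality gives $|D_h|\le\sigma$ on $J$. Otherwise $\int_J|D_h|=|\int_JD_h|\lesssim1$, since this integral telescopes. Thus $\int_Jd_h\lesssim1$ for all $h$, and there is $\tau\in J$ with $\int_0^1d_h(\tau)\,dh\lesssim\sigma^{1/2}$.

With $\chi$ as in the proof of Proposition \ref{trap}, put $W_0=\int\chi(h)\mathcal W(\tau+h)\,dh$. Let $\Omega_0=\dot\theta(\tau)\simeq\delta^{-1/2}$. Note that $\norm{W_0}_X^2+\norm{W_0}_{L^\I}^\alpha\lesssim\Omega_0$, and that $\sup_{|x|\le1}|W_0|\ge1$. Averaging \eqref{Weq} and using \eqref{d1}, we see that $g=e^{ix^2/8}W_0$ satisfies
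\[
 |g''+(x^2/16-\Omega_0)g+F(g)|\le\sigma^{2/5}.
\]
The current $j=\Im\bar gg'$ has $|j'|\le\sigma^{1/3}$ and $xj\ge x^2|W_0|^2/8-2|W_0'|^2$. Let $N=\sigma^{-1/100}$. Since $\int_{-N}^Nxj(0)\,dx=0$, integration gives
\[
 \int_{-N}^N(|g'|^2+x^2|g|^2)\,dx\lesssim\Omega_0 .
\]
The function $|g'|^2+(x^2/16-\Omega_0)|g|^2+\frac2{p+1}|g|^{p+1}$ has derivative at least $-2\sigma^{2/5}|g'|$ for $x>0$. Compare its value at $x_0=8\sqrt{\Omega_0}$ with its mean on $[x_0,N]$. This gives $|g'(x_0)|^2+\Omega_0|g(x_0)|^2\le\sigma^{1/200}$. On $[-x_0,x_0]$ the coefficient of $g$ in the equation is $O(\Omega_0)$. So Gronwall's inequality gives $|g|\le e^{C\Omega_0}\sigma^{1/400}=o(1)$ there. This contradicts $\sup_{|x|\le1}|W_0|\ge1$.

\emph{Case 2: $\kappa(\te)=b(\te)/2$.} Let $\tau_0$ be the last time at which $\kappa=3b/4$. After $\tau_0$ we have $\dot q_1\le-1$. Hence
\begin{equation}\label{drop}
 \te-\tau_0\le1,\qquad\kappa(\te)-\kappa(\tau_0)\le-b(\te)/5 .
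\end{equation}
We shall contradict \eqref{three}. To apply it, we must control the mass after $\te$. Put
\[
 \Theta=1+\sup_{\tau\ge\te}e^{-(\tau-\te)/10}\,t^{\sigma-1}\max(G,0),\qquad N=20\log(\Theta\sigma^{-6}).
\]
The number $\Theta$ is invariant under shifts, and $\Theta\lesssim e^{7\sigma\te}$ by Proposition \ref{trap}. If $\te-N<\ti$, it follows that $\Theta\lesssim e^{7\sigma N}$.

If $\te-N\ge\ti$, shift $\tau_1=\te-N$ to $0$ and take $z$ from Lemma \ref{mass}. Then $G(0)\ge-K(0)/2\ge-1/\sigma$. By \eqref{pc}, $\int_\tau^{\tau+1}\Pi\lesssim\sigma^{-2}\Theta t^{11/10}$ for $\tau\ge N$. By H\"older's inequality, the integral of \eqref{dmass} over $\tau\ge N$ is at most
\[
 C\int_N^\I t^{\sigma-1}\Pi^{p/(p+1)}d\tau\lesssim\sigma^{-2}\Theta e^{-N/20}=\sigma^4 .
\]
Hence $\norm{v-z}^2\le\norm Q^2+Cb_1^{5/4}$ for all $\tau\ge0$. Proposition \ref{trap} now applies with $M\lesssim1$, and it gives $\Theta\lesssim e^{7\sigma N}$ again.

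In both situations $\Theta\lesssim(\Theta\sigma^{-6})^{140\sigma}$. Thus $\Theta\lesssim1$ and $N=(120+o(1))\log(1/\sigma)$. In the second situation, $b_1\simeq b(\te)$ by Lemma \ref{stable} (2). So Lemma \ref{window} applies on $[\tau_0,\te]$ with $\eta=Cb(\te)^{5/4}$. In the first situation we apply it to the unshifted solution with $z=0$, and in the second to the shifted one. It gives $\kappa(\te)-\kappa(\tau_0)\ge-Cb(\te)^{9/8}$, contrary to \eqref{drop}.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}
\begin{proof}[Proof of Theorem \ref{main1}]
In cases (1) and (3), $\norm u_{L^{p+1}}\to0$. The quantity $K$ is bounded in case (1) and unbounded in case (3). So the cases exclude each other. Let $\ell(u_0)\le\ell(Q_p)$ and $u_0\notin S_+\cup T_+$. Such data exist on the segment from $0$ to $Q_p$, by connectedness.

\emph{Step 1: convergence.} By Proposition \ref{global} and Lemma \ref{stable}, the conditions \eqref{reg}, \eqref{fine} and $|q|\lesssim\zeta$ hold for all large $\tau$, after translating $x_*$ to $0$. Apply Proposition \ref{diff} with $\tau_2=\I$ to $v$ and its shift by $h\in(0,1]$. Then
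\[
 |\dot D|\lesssim b^6\Big(|D|+\exp\Big(-c\int_{\tau_1}^\tau b^4\Big)\Big).
\]
If $D$ has arbitrarily large zeros, Gronwall's inequality, applied backward from them, shows that $D$ decays exponentially. Otherwise $D$ eventually has a fixed sign. The bounded function $\int_\tau^{\tau+h}\log\beta$ has derivative $-D$, so it converges in either case. Since $h$ is arbitrary and $\log\beta$ is Lipschitz, $\beta$ converges to a positive limit.

For large $\tau_1$ we may now apply Proposition \ref{diff} to all shifts $h>0$. By \eqref{d1} and \eqref{d2}, $q$, $\dot\theta$ and $\mathcal W$ are Cauchy as $\tau\to\I$, the last one in $X$. The limits $\Omega$ of $\dot\theta$ and $W\ne0$ of $\mathcal W$ solve \eqref{profile} by \eqref{Weq}. Comparing $v$ with its reflection, for which $D=0$, shows that $W$ is even and that $q_2,q_3\to0$. This proves (3), with a pair $(W,\Omega)$ that may still depend on $u_0$.

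\emph{Step 2: the law \eqref{law}.} Let $f,\lambda,\omega$ now denote the limits in the frame. Then $\kappa=2\lambda$ and $\Omega=\omega/(2\lambda)$. Also $\omega=1+o(1)$, $\sigma\lesssim\lambda^{20}$, and
\begin{equation}\label{stat}
 f''-\omega f+i\lambda(\Lambda-\sigma)f+F(f)=0,\qquad\norm{f-R}_X\lesssim\lambda^{20}.
\end{equation}
Let $\chi$ be a smooth even cutoff equal to $0$ for $|y|\le1/\lambda$ and to $1$ for $|y|\ge1/\lambda+1$. Such cutoffs are uniformly bounded on $X$. We claim that
\begin{equation}\label{decay}
 |f(y)|\lesssim e^{-0.8|y|}\quad(|y|\le1/\lambda+2),\qquad\norm{\chi f}_X\lesssim\lambda^{-1}e^{-0.8/\lambda}.
\end{equation}
Kato's inequality for $e^{i\lambda y^2/4}f$ gives $|f|''\ge0.64|f|$ for $C\le y\le1.1/\lambda$. By the maximum principle,
\[
 |f(y)|\lesssim e^{-0.8y}+\norm{\chi f}_X\,e^{-0.8(1.1/\lambda-y)}\qquad(0\le y\le1.1/\lambda).
\]
The semigroup generated by $i(\partial_y^2-\omega)-\lambda(\Lambda-\sigma)$ has norm at most $e^{-(1/4-\sigma)\lambda s}$ on $X$. So the linear operator in \eqref{stat} has an inverse of norm $O(1/\lambda)$. Apply this to $\chi f$. The nonlinear term is $O(\lambda^{20}\norm{\chi f}_X)$. The commutator is $O(e^{-0.8/\lambda}+e^{-0.08/\lambda}\norm{\chi f}_X)$, because the equation bounds local derivatives of $f$ by $f$. This proves \eqref{decay}.

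For $k>0$ put $\mathfrak k(k)=k^{2\iota-1}e^{-ik^2/2\lambda}$, where $2\iota=\frac12+\sigma-i\omega/\lambda$. Write $\hat F$ for the Fourier transform of $F(f)\in L^1\cap H^1$. Equation \eqref{stat} becomes $(k\mathfrak k\hat f)'=\mathfrak k\hat F/(i\lambda)$. The right side is integrable, and $k\mathfrak k\hat f\to0$ at infinity because $k\hat f\in L^2$. Integrate $\partial_k|k\mathfrak k\hat f|^2=2\lambda^{-1}k^{2\sigma}\Im(\overline{\hat f}\hat F)$ and use $\int_0^\I\Im(\overline{\hat f}\hat F)=0$. We obtain the flux identity
\begin{equation}\label{flux}
 |\mathcal A|^2=4\sigma\lambda\,\mathcal N(f),\qquad\mathcal A=\int_0^\I\mathfrak k\hat F\,dk,\qquad
 \mathcal N(f)=\int_0^\I\frac{1-k^{2\sigma}}{2\sigma}\Im(\overline{\hat f}\hat F)\,dk .
\end{equation}

The functional $\mathcal N$ is $C^{1,1}$ on bounded sets of even functions in $X$, uniformly in $\sigma$. It vanishes on real functions. The function $f_0=e^{-i\lambda y^2/4}Q$ is $f+O_X(\lambda^2)$, and it solves $f_0''-f_0+i\lambda\Lambda f_0+F(f_0)=O(\lambda^2)$ in $L^1\cap L^2$. For $f_0$, the factor $\Im(\overline{\hat f}\hat F)$ is therefore $\frac\lambda2\partial_k(k|\hat f_0|^2)$, up to a term contributing $O(\lambda^2)$. Integration by parts gives
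\begin{equation}\label{Nval}
 \mathcal N(f)=(1+o(1))\lambda\norm Q^2/4 .
\end{equation}

To evaluate $\mathcal A$, define $\mathcal K(y)=\int_0^\I\mathfrak k(k)\cos(ky)\,dk$ by rotating the contour to $\arg k=-\pi/4$. Then $\mathcal K(0)=\frac12(2\lambda)^\iota e^{-i\pi\iota/2}\Gamma(\iota)$, where $\Gamma$ is Euler's function. Stirling's formula gives
\begin{equation}\label{stirling}
 |\mathcal K(0)|^2=(1+o(1))\pi\lambda e^{-\pi\omega/\lambda},\qquad\partial_\omega\log|\mathcal K(0)|^2=-(1+o(1))\pi/\lambda .
\end{equation}
The even function $g=e^{-i\lambda y^2/4}\mathcal K/\mathcal K(0)$ solves $g''=(\omega-\lambda^2y^2/4+i\lambda\sigma)g$ with $g(0)=1$. Hence $|g|+|\partial_\omega g|\lesssim e^{1.1|y|}$ for $|y|\le2/\lambda$, and $g\to\cosh y$ locally as $\sigma\to0$. By \eqref{decay}, $\norm{\chi F(f)}_{L^1\cap H^1}\lesssim e^{-3/\lambda}$. Therefore
\begin{equation}\label{Aval}
 \frac{\mathcal A}{\mathcal K(0)}=\frac1{\sqrt{2\pi}}\int e^{i\lambda y^2/4}g\,(1-\chi)F(f)\,dy+\frac1{\mathcal K(0)}\int_0^\I\mathfrak k\,\widehat{\chi F(f)}\,dk
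\end{equation}
tends to $(2\pi)^{-1/2}\int Q^5\cosh y\,dy$. Since $Q^5=Q-Q''$, this last integral equals $2\lim_{y\to\I}e^yQ=2\sqrt2\cdot3^{1/4}$. Now \eqref{flux}--\eqref{stirling} give $\sigma=(1+o(1))\frac8{\pi\lambda}e^{-\pi\omega/\lambda}$. This is \eqref{law}.

\emph{Step 3: universality.} Take two such solutions $v$ and $v^\sharp$. By \eqref{law}, $\Omega-\Omega^\sharp=o(1)$. The limit of $q$ satisfies $\Phi(q)=O(b^{17})$, so it is $o(1)$, and likewise for $q^\sharp$. Hence the limit of $D$ is $o(1)$, and Proposition \ref{diff} applies for large $\tau$. The functions $U,Y,H,D$ in its proof converge. By \eqref{cone}, their limits satisfy $U+Y+H\lesssim b^2|D|$.

Let $\tilde f$ be the limit of $\mathcal Tf^\sharp$. It solves \eqref{stat} with the same $\lambda$ and with $\tilde\omega=\varrho^2\omega^\sharp=2\lambda\Omega^\sharp$. Since $\log\varrho^2=D/2+O(b^2|D|)$ and $\norm{h_0}_X\lesssim b^{10}|D|$, we have
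\[
 |\omega-\tilde\omega|\simeq|D|=o(\lambda),\qquad\norm{f-\tilde f}_X\lesssim|D|,\qquad\norm{\Im(f-\tilde f)}_X\lesssim\lambda|D| .
\]
The function $\tilde f$ also satisfies \eqref{decay} and \eqref{flux}. Because $\mathcal N$ vanishes on real functions and $\norm{\Im f}_X\lesssim\lambda$, we get $|\mathcal N(f)-\mathcal N(\tilde f)|\lesssim\lambda|D|$. By \eqref{Nval}, $\log\mathcal N$ changes by $O(|D|)$ when we pass from $(f,\omega)$ to $(\tilde f,\tilde\omega)$.

The same is true of \eqref{Aval}. For its first term, use $|F(f)-F(\tilde f)|\lesssim e^{-3|y|}|D|$ on $\operatorname{supp}(1-\chi)$, together with the bounds on $g$ and $\partial_\omega g$. For its second term, use $\norm{\chi(F(f)-F(\tilde f))}_{L^1\cap H^1}\lesssim e^{-3/\lambda}|D|$, $|\partial_\omega\mathfrak k|=\lambda^{-1}|\mathfrak k\log k|$ and \eqref{stirling}.

By \eqref{flux}, $\log|\mathcal K(0)|^2$ thus changes by $O(|D|)$. By \eqref{stirling}, it changes by at least $c|D|/\lambda$. Hence $D=0$, and so $(W,\Omega)=(W^\sharp,\Omega^\sharp)$.
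\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $u_0$ be a minimizer. Then $\ell(u_0)\le\ell(Q_p)$, and $cu_0\in S_+$ for $0\le c<1$. Since $T_+$ is open and disjoint from $S_+$, we have $u_0\notin T_+$. By Theorem \ref{main1}, $u_0$ is in case (3).

Now consider any solution in case (3); constants may depend on it. The limit of the $L^\I$ norm follows from $X\subset L^\I$. Shift a large time to $0$. The shifted solution is bounded in $X$ for $0\le\tau\le1$, so its increments there are bounded in $H^1$ by Duhamel's formula. Undoing the shift gives
\[
 \norm{v(-1/t')-v(-1/t)}_{\dot H^s}\lesssim t^{(s-\sigma)/2}\qquad(t\le t'\le2t,\ 0\le s\le1).
\]
Summing over dyadic intervals, we see that $v$ converges in $H^s$ for $s<\sigma$. If $v$ converged in $H^\sigma$, then $\mathcal W$ would tend weakly to $0$, because the shifts act on $\dot H^\sigma$ as unitary dilations. This is impossible, since $W\ne0$.
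\end{proof}

\end{document}
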